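\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\one{{\mathbf 1}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\eps{{\varepsilon}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Jacobians of Random Graphs]{On Jacobians of Random Graphs down to the Connectivity Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove the conjecture of Clancy, Kaplan, Leake, Payne, and Wood that the Jacobian of the random graph $G(n,q)$ is cyclic with probability tending to $\prod_{i\ge1}\zeta(2i+1)^{-1}$. This was known for $q=1/2$, by work of Nguyen and Wood. We prove it whenever $n\min(q,1-q)-\log n\to\infty$. In the same range, we determine the probability that the Jacobian with its duality pairing has a given isomorphism type at finitely many primes and is cyclic at all others. We also show that this is exactly the range in which the graph is connected with high probability and obeys these laws.
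\end{abstract}

\maketitle

\section{Introduction}

About four graphs in five have a cyclic Jacobian. Clancy, Kaplan, Leake, Payne, and Wood \cite{CKLPW} accounted for this with a heuristic, first proposed in \cite{CLP}, that gives a group $\Gamma$ with duality pairing $\delta$ the weight $1/(\#\Gamma\cdot\#\Aut(\Gamma,\delta))$. Their main theorem confirms the heuristic, one prime at a time, for cokernels of Haar random symmetric matrices over $\Z_p$. This paper proves a version for the Jacobians themselves that involves all primes at once, and finds the exact range of edge probabilities in which it holds.

\subsection{The pairing}
Let $G$ be a connected graph on $V=\{1,\dots,n\}$, with Laplacian $L$. The Jacobian $\Jac(G)$ is the group of vectors in $\Z^V$ with sum zero, modulo $L\Z^V$. Each such vector has the form $Lf$ with $f\in\Q^V$, and
\[
\langle Lf,Lg\rangle=f^tLg \pmod \Z
\]
defines a duality pairing on $\Jac(G)$, that is, a perfect symmetric bilinear map to $\Q/\Z$. For a finite set of primes $P$, we write $\Jac(G)_P$ for the sum of the Sylow $p$-subgroups with $p\in P$, with the restricted pairing. A $P$-group is a finite abelian group whose order has all its prime factors in $P$. By \cite[Proposition~7]{CKLPW},
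\[
\mu_P(\Gamma,\delta)=\frac{\prod_{p\in P}\prod_{i\ge1}(1-p^{1-2i})}{\#\Gamma\cdot\#\Aut(\Gamma,\delta)}
\]
is a probability measure on isomorphism classes of $P$-groups with duality pairing. It is the product of the measures $\mu_p$ for $p\in P$.

\subsection{Conjectures and earlier work}
Let $G=G(n,q)$ be the Erd\H{o}s--R\'enyi random graph. The conjectures of \cite{CKLPW} predict that, for each fixed $0<q<1$, the law of $\Jac(G)_P$ tends to $\mu_P$ and $\Jac(G)$ is cyclic with probability tending to $\prod_{i\ge1}\zeta(2i+1)^{-1}$. Remark~2 of that paper suggests that $q$ may also be allowed to approach $0$ or $1$.

Much is known at finitely many primes. For fixed $q$, Wood \cite{Wood} found the limiting distribution of the group $\Jac(G)_P$, and Hodges \cite{Hodges} found that of the group with its pairing. Shen \cite{Shen} gave rates of convergence for symmetric matrices with independent entries. Jung, Lee, and Yu \cite[Theorem~1.7]{JLY} extended Wood's theorem, without the pairing, to $\min(q,1-q)\ge c\log n/n$ for any constant $c>1$.

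Cyclicity is harder, because it depends on primes that may be exponentially large in $n$. Nguyen and Wood \cite[Theorem~1.1]{NW25} proved the cyclicity conjecture for $q=1/2$, together with a refinement that prescribes the group at small primes. Finding the sharp sparsity threshold for global results of this kind is raised as a problem in \cite[Section~1]{JLY}. Even for matrices with independent entries and no symmetry, the global theorem of \cite{NW22} assumes density at least $n^{-1+\eps}$.

\subsection{Results}

\begin{thm}\label{T:main}
Let $q=q(n)\in(0,1)$ and $G=G(n,q)$. The following are equivalent.
\begin{enumerate}
\item[(a)] We have $n\min(q,1-q)-\log n\to\infty$.
\item[(b)] For every finite set of primes $P$ and every $P$-group $\Gamma$ with duality pairing $\delta$, the probability that $G$ is connected, that $\Jac(G)_P\cong(\Gamma,\delta)$, and that the Sylow $p$-subgroup of $\Jac(G)$ is cyclic for every $p\notin P$ tends to
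\[
\frac{\prod_{p\in P}(1-p^{-1})}{\#\Gamma\cdot\#\Aut(\Gamma,\delta)}\ \prod_{i=1}^\infty\zeta(2i+1)^{-1}.
\]
\end{enumerate}
\end{thm}

\noindent Condition (a) says that both $G$ and its complement are connected with probability tending to $1$. Taking $P$ empty gives \cite[Conjecture~2]{CKLPW}.

\begin{cor}
If \textup{(a)} holds, and in particular if $0<q<1$ is fixed, then $\Jac(G(n,q))$ is cyclic with probability tending to $\prod_{i\ge1}\zeta(2i+1)^{-1}\approx .7935$.
\end{cor}

We write $r_p$ for the $p$-rank of $\Jac(G)$. The implication from (a) to (b) combines the next two theorems. Most of the work goes into the first.

\begin{thm}\label{T:large}
If \textup{(a)} holds, then
\[
\lim_{z\to\infty}\ \limsup_{n\to\infty}\ \PP(r_p\ge2\text{ for some prime }p>z)=0.
\]
\end{thm}

\begin{thm}\label{T:local}
If \textup{(a)} holds, then $\PP(\Jac(G)_P\cong(\Gamma,\delta))\to\mu_P(\Gamma,\delta)$ for every finite set of primes $P$ and every $P$-group $\Gamma$ with duality pairing $\delta$.
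\end{thm}

\begin{rem}
Conjecture~1 of \cite{CKLPW} predicts the limiting average of every bounded function of $\Jac(G)$. In that generality it is false. By Theorem~\ref{T:local}, each single group occurs with probability tending to $0$, while for each $n$ only finitely many groups occur. Hence there are $n_1<n_2<\cdots$ and disjoint finite sets $S_k$ of groups such that $\Jac(G(n_k,q))\in S_k$ with probability tending to $1$. The average of a bounded function equal to $(-1)^k$ on $S_k$ has no limit.
\end{rem}

\begin{rem}
For a disconnected graph one may still study the torsion subgroup of the cokernel of $L$. We do not determine its distribution below the connectivity threshold. At the other end of the range, where $q$ is close to $1$, the graph is connected and it is the distribution in (b) that fails.
\end{rem}

\subsection{Outline of the proof}
Fix two vertices $a$ and $b$, and redistribute at random the edges that join them to the rest of the graph. This leaves unchanged the minor of $L$ obtained by deleting $a$ and $b$. The minor has $O(n)$ prime factors, and these include every $p$ with $r_p\ge2$. For such a prime, a certain random subset sum must typically vanish modulo $p$. Both the reshuffling of neighbors and the use of a minor to shorten the list of primes come from the work of Nguyen and Wood \cite{NW22,NW25}.

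We need the subset sum to vanish with probability $O(1/p)+o(1/n)$, uniformly in $p$. At the threshold it has only about $2\log n$ terms, hence about $n^{1.39}$ outcomes, and its terms depend on the whole graph. We proceed in two steps. In Section~\ref{S:level} we show that every nonconstant vector in the kernel of $L$ modulo a large prime has mostly very small level sets. In Section~\ref{S:large} we pass from this global property to the values of the vector near $a$ and $b$, by following a descending chain of algebraic varieties. Theorem~\ref{T:local} is proved by the moment method in Section~\ref{S:moments}, and Theorem~\ref{T:main} is deduced in Section~\ref{S:threshold}.

\section{Harmonic Functions on Random Graphs}\label{S:prelim}

Until Section~\ref{S:threshold}, we assume (a) and take $n$ to be large. Put
\[
\alpha=\min(q,1-q),\qquad d=\alpha n,\qquad b_0=\frac{\log d}{4\alpha}=o(n).
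\]
Condition (a) is equivalent to $nq(1-q)-\log n\to\infty$. Let $H$ be $G$ if $q\le1/2$, and the complement of $G$ otherwise. \emph{Neighbors are always taken in $H$}, which is distributed as $G(n,\alpha)$. For $a\ne b$, let $T_{ab}$ be the set of vertices outside $\{a,b\}$ that are adjacent to exactly one of $a$ and $b$. This set is the same for $G$ and $H$. The letters $C$ and $c$ denote positive constants that may change from line to line.

Let $\xi_{xy}$ be the indicator of the edge $xy$ in $G$. A function $v$ from $V$ to an abelian group is \emph{harmonic at $x$} if
\[
(Lv)(x)=\sum_y\xi_{xy}(v(x)-v(y))
\]
vanishes, and \emph{harmonic} if this holds for all $x$. Its \emph{level sets} are its nonempty fibers. We write $L[B]$ for the principal submatrix on $B\subseteq V$.

With high probability $G$ is connected \cite[Theorem~7.3]{Bollobas}. In that case, the harmonic functions $V\to\F_p$ form a space of dimension $1+r_p$, and $1\le\det L[B]\le n^n$ for all $B\ne V$. We often use the fact that a positive integer at most $(2n)^n$ has at most $3n$ prime factors, counted without multiplicity.

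\subsection{Expansion and rank}

\begin{lemma}\label{L:expand}
With high probability, the following hold for every nonempty $A\subseteq V$.
\begin{enumerate}
\item All but $O(n^2/(d|A|))$ vertices have between $\alpha|A|/2$ and $3\alpha|A|/2$ neighbors in $A$.
\item If a set $S\subseteq V\setminus A$ of even size is split into pairs of consecutive elements, then all but $O(n^2/(d|A|))$ of these pairs $\{a,b\}$ have $|T_{ab}\cap A|\ge\alpha|A|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $|A|\ge10$. For fixed $X\subseteq V$, the sum over $x\in X$ of the number of neighbors of $x$ in $A$ is a sum of independent variables in $[0,2]$, with mean between $.9\alpha|X||A|$ and $\alpha|X||A|$. By Chernoff's inequality, the probability that every $x\in X$ has too few neighbors, or that every $x\in X$ has too many, is at most $2e^{-c\alpha|X||A|}$. This is at most $9^{-n}$ when $|X|\ge Cn/(\alpha|A|)$, and (1) follows by summing over $X$ and $A$. Part (2) is proved in the same way, with $X$ a set of pairs, since $|T_{ab}\cap A|$ has mean at least $\alpha|A|$.
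\end{proof}

Call $B\subseteq V$ \emph{small} if $1\le|B|\le b_0$. For $i\in\{0,1\}$, let $U_i(B)$ be the set of vertices outside $B$ with exactly $i$ neighbors in $B$. Let $\cE$ be the event that $U_0(B)$ and $U_1(B)$ are nonempty for all small $B$.

\begin{lemma}\label{L:sparse}
\begin{enumerate}
\item For each fixed $C$,
\[
\sum_{B\text{ small}}C^{|B|}\,\PP\bigl(U_0(B)=\emptyset\text{ or }U_1(B)=\emptyset\bigr)\to0 .
\]
In particular $\PP(\cE)\to1$. On $\cE$, no harmonic function has small support.
\item With high probability there is a set $Z$ of at most $\sqrt n$ vertices such that, for all $a,a'\notin Z$, no function with small support is harmonic outside $\{a,a'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=|B|$. The sizes of $U_0(B)$ and $U_1(B)$ are binomial, with means $(n-b)(1-\alpha)^b$ and $(n-b)b\alpha(1-\alpha)^{b-1}$. If $b\le n/d^2$, both means are at least $bd(1-b/n-\alpha b)\ge b(d-2)$. If $n/d^2<b\le b_0$, then $(1-\alpha)^b\ge d^{-1/2}$ and $\alpha b\le\log d$, so both are at least $bd^{1/3}$, while $\binom nb\le(ed^2)^b$. Put
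\[
\omega=ne^{2-d}+ed^2e^{-d^{1/3}},
\]
which tends to $0$. The sum in (1) is at most $2\sum_{b\ge1}(C\omega)^b=o(1)$.

A binomial variable of mean $y$ is at most $2$ with probability $O((1+y)^2e^{-y})$. So the expected number of pairs $(B,i)$ with $B$ small and $|U_i(B)|\le2$ is $O(d^2\omega)=O(\log^2n)$. Form $Z$ by choosing one vertex from each such nonempty $U_i(B)$. Then $|Z|\le\sqrt n$ with high probability, and on $\cE$ no $U_i(B)$ is contained in a pair $\{a,a'\}$ disjoint from $Z$.

Finally, suppose $v$ has support $B$. If $x\in U_0(B)$, and $x'\in U_1(B)$ has the neighbor $y\in B$, then $(Lv)(x)-(Lv)(x')=\pm v(y)\ne0$. So $v$ is not harmonic at both $x$ and $x'$.
\end{proof}

\begin{lemma}\label{L:corank}
With high probability, $L[B]$ has corank at most $3n/\sqrt d$ modulo $p$, for all $B\ne V$ and all primes $p$.
\end{lemma}

\begin{proof}
Suppose $G$ is connected and the bound fails. Since $L[B]$ is symmetric, there is $I\subseteq B$ such that $L[I]$ is invertible modulo $p$ and has the same rank as $L[B]$. Choose $x\in B\setminus I$ and $W\subseteq B\setminus(I\cup\{x\})$ with $|W|=\lfloor3n/\sqrt d\rfloor$. Then $p$ divides $\det L[I\cup\{x\}]\ne0$, and $L[W]$ is determined modulo $p$ by the rows indexed by $I$.

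Now fix $I$, $x$ and $W$, and condition on the edges meeting $I\cup\{x\}$. There are at most $3n$ choices for $p$, and each determines the graph induced on $W$. A given graph on $W$ has probability at most $(1-\alpha)^{\binom{|W|}2}\le e^{-4n}$. There are at most $n3^n$ choices for $I$, $x$ and $W$.
\end{proof}

\subsection{Random sums modulo $p$}
The next two lemmas are versions of classical estimates of Hal\'asz \cite{Halasz} and Kesten \cite{Kesten}, and the proofs follow the method of Hal\'asz. A \emph{random subset sum} of a sequence includes each term independently with probability $1/2$. The \emph{concentration} of a random variable is the largest probability with which it takes one value.

\begin{lemma}\label{L:pd}
Let $\psi:\F_p\to[0,1]$ be positive definite, with $\psi(0)=1$ and $\|\psi\|_1\le p/2$. For $0<\eps\le1/4$, the set $T=\{\psi\ge1-\eps\}$ has at most $1+6\sqrt\eps\,\|\psi\|_1$ elements.
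\end{lemma}

\begin{proof}
Since $\psi$ is positive definite, $\sqrt{1-\psi}$ is subadditive. Let $\ell=\lfloor1/(2\sqrt\eps)\rfloor\ge1/(4\sqrt\eps)$. The $\ell$-fold sumset of $T$ lies in $\{\psi\ge3/4\}$, which has at most $\frac43\|\psi\|_1<p$ elements. The Cauchy--Davenport inequality gives $\ell(|T|-1)\le\frac43\|\psi\|_1$.
\end{proof}

\begin{lemma}\label{L:LO}
\begin{enumerate}
\item A random subset sum of $t$ nonzero elements of $\F_p$ has concentration at most $1/p+C/\sqrt t$.
\item For each $\gamma>0$ there is $k$, independent of $p$, with the following property. If a random element of $\F_p$ has concentration at most $\rho\le1/2$, then the sum of $k$ independent copies has concentration at most $1/p+\gamma\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fourier inversion and H\"older's inequality, the concentration in (1) is at most $\frac1p\sum_{s\in\F_p}|\cos(\pi s/p)|^t\le1/p+C/\sqrt t$. For (2), let $\psi$ be the squared absolute value of the characteristic function. Then $\|\psi\|_1\le p\rho$ by Parseval's identity. By Lemma~\ref{L:pd}, the concentration of the sum is at most
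\[
\frac1p\sum_s\psi(s)^{k/2}\le\frac1p+6\sqrt\eps\,\rho+(1-\eps)^{k/2-1}\rho .
\]
Take $\eps$ small and then $k$ large.
\end{proof}

\section{Level Sets of Harmonic Functions}\label{S:level}

In this section, we bound the level sets of harmonic functions modulo all large primes at once. In both propositions, we reveal some of the equations $(Lv)(x)=0$ in order to determine $p$ and $v$, and then show that the remaining equations are unlikely to hold.

\subsection{The largest level set}
Put $\eta_p=(1/p+1/d)^{1/20}$, and let $Z$ be as in Lemma~\ref{L:sparse}.

\begin{prop}\label{P:largest}
There is a constant $p_0$ such that, with high probability, the following holds for all primes $p\ge p_0$ and all nonconstant $v:V\to\F_p$. If $v$ is harmonic, or if $p\le n^2$ and $v$ is harmonic outside two vertices of $V\setminus Z$, then every level set of $v$ has at most $\eta_pn$ elements.
\end{prop}

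\begin{proof}
Assume that $G$ is connected and satisfies Lemmas~\ref{L:expand}--\ref{L:corank}, and let $v$ be a counterexample. Subtracting a constant, we may suppose $v$ vanishes at more than $\eta_pn$ vertices. Let $D$ be the set where $v$ is not harmonic. The support $A$ of $v$ has more than $b_0$ elements. Put
\[
(\sigma,t)=\begin{cases}(\lfloor n/5\rfloor,\ (\log d)/8)&\text{if }|A|\le n/2,\\ (\lfloor\eta_pn/3\rfloor,\ d/4)&\text{if }|A|>n/2.\end{cases}
\]
Choose a set $S$ of $2\sigma$ vertices outside $A\cup D$, split it into consecutive pairs, and let $B=V\setminus S$. Let $K$ be the space of functions $V\to\F_p$ that vanish on $S$ and are harmonic on $B\setminus D$. Then $\dim K\le3n/\sqrt d+2\le\sigma/4$. Call $w\in K$ \emph{eligible} if, for at least $3\sigma/4$ of the pairs $\{a,b\}$, the set $T_{ab}$ contains at least $t$ vertices of the support of $w$. By Lemma~\ref{L:expand}(2), $v$ is eligible. Moreover, either $p\le n^2$ or $p$ divides $\det L[B]\ne0$.

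We bound the probability of this configuration for fixed $S$ and $D$. Condition on the edges inside $S$, the edges inside $B$, and the sums $\xi_{ay}+\xi_{by}$ for all pairs $\{a,b\}$ and all $y\in B$. This determines $L[B]$, a list of at most $n^2+3n$ primes, and for each prime the space $K$ and its eligible elements. Each $y\in T_{ab}\cap B$ is joined to $a$ or to $b$ according to an independent fair coin. To the pair $\{a,b\}$ with $a<b$ we attach the equation $\sum_y\xi_{ay}w(y)=0$, which says that $w\in K$ is harmonic at $a$.

Fix $p$. Some set $R$ of at most $\sigma/4$ pairs cuts out the same subspace of $K$ as all $\sigma$ pairs. Fix $R$, reveal its coins, and let $w$ be the first eligible element, in some fixed order, that satisfies its equations. Then $w$ must satisfy all the other equations. By Lemma~\ref{L:LO}(1), applied to at least $\sigma/2$ pairs outside $R$, and summing over $R$, the probability is at most $2^\sigma(1/p+C/\sqrt t)^{\sigma/2}$.

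In the first case, the total probability is at most $n^{O(1)}4^n(1/p_0+o(1))^{\sigma/2}$, which tends to $0$ if $p_0$ is large. In the second case, $1/p+C/\sqrt t\le C(\sigma/n)^{10}$, so each value of $\sigma$ contributes at most
\[
n^{O(1)}\binom n{2\sigma}2^\sigma\bigl(C(\sigma/n)^{10}\bigr)^{\sigma/2}\le n^{O(1)}(C\sigma/n)^{3\sigma}.
\]
Since $n^{.9}\le\sigma\le\eta_{p_0}n$, the sum over $\sigma$ also tends to $0$ if $p_0$ is large.
\end{proof}

\subsection{Typical level sets}

\begin{prop}\label{P:typical}
For each $0<\eta<1$ there is $\Lambda$ such that, with high probability, for all primes $p\ge\Lambda$ and all nonconstant harmonic $v:V\to\F_p$, fewer than $\eta n$ vertices lie in level sets of size at least
\[
\Lambda n/p+(\log n)^{1/5}.
\]
\end{prop}

\noindent We first estimate the probability that one given function is harmonic. Recording the level set of a vertex will cost a factor of about $n/\lambda$ when the level sets have size $\lambda$, so the extra factor $\gamma$ below is essential.

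\begin{lemma}\label{L:order}
There is an absolute constant $C$ such that the following holds for each $0<\gamma<1$ and all large $n$. Let $A\subseteq W\subseteq V$ with $|A|=un>0$. Suppose $v:V\to\F_p$ takes each value at most $\lambda$ times on $A$, where $4n/(\gamma p)\le\lambda\le\gamma n/4$. Condition on all $\xi_{xy}$ with $\{x,y\}\not\subseteq W$. Then the probability that $v$ is harmonic on $W$ and the conclusion of Lemma~\ref{L:expand}(1) holds is at most
\[
(\gamma\lambda/n)^{|W|}e^{Cn/u}.
\]
\end{lemma}

\begin{proof}
Let $k$ be given by Lemma~\ref{L:LO}(2) for $\gamma/4$. Fix an ordering of $W$. For $x\in W$, let $j_x$ and $h_x$ be the numbers of neighbors and of non-neighbors of $x$ among the vertices of $A$ that come after $x$. Put
\[
\beta_x=\begin{cases}1&\text{if }j_x=0,\\ \lambda n/(h_x+1)^2&\text{if }1\le j_x<k,\\ \gamma\lambda n/(h_x+1)^2&\text{if }j_x\ge k.\end{cases}
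\]
Go through $W$ in order. At $x$, first reveal $j_x$ and the edges to later vertices outside $A$. The later neighbors of $x$ in $A$ now form a uniformly random subset of size $j_x$, and harmonicity at $x$ prescribes the sum of $v$ over this subset.

We claim that this has probability at most $\beta_x$. If $1\le j_x<k$, condition on all but one element of the subset, to get the bound $\lambda/(h_x+1)$. If $j_x\ge k$, we may assume $\beta_x<1$, so $h_x+1>\sqrt{\gamma\lambda n}\ge2\lambda$. Condition on all but $k$ elements. These are drawn without replacement from $h_x+k>\sqrt{\gamma n}$ vertices, so any outcome is at most twice as likely as it is with replacement. Lemma~\ref{L:LO}(2) gives the bound
\[
2\Bigl(\frac1p+\frac{\gamma\lambda}{4(h_x+1)}\Bigr)\le\frac{\gamma\lambda}{h_x+1}\le\beta_x,
\]
as claimed.

Let $\mathcal H$ be the event that $v$ is harmonic on $W$. The claim gives $\E[\one_{\mathcal H}\prod_x\beta_x^{-1}]\le1$. Write $\E'$ for the average over all orderings, with the graph fixed. By Jensen's inequality,
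\begin{equation}\label{E:jensen}
\E\Bigl[\one_{\mathcal H}\exp\Bigl(-\sum_{x\in W}\E'\log\beta_x\Bigr)\Bigr]\le1 .
\end{equation}
Since $\lambda\ge1$, we have $\log\beta_x\le\log(\gamma\lambda/n)+e_x$, where
\[
e_x=2\log\frac n{h_x+1}+\one_{j_x<k}\log\frac1\gamma+\one_{j_x=0}\log n\le4\log n .
\]
Suppose $x$ has between $ud/2$ and $3ud/2$ neighbors in $A$. For a random ordering, $j_x$ and $h_x$ are uniform on initial segments of $\{0,1,\dots\}$ with at least $ud/2$ and $un/4$ elements, respectively. As $d\ge\log n$,
\[
\E'e_x\le2\log\frac{4e}u+\frac{2k\log(1/\gamma)+2\log n}{ud}\le\frac Cu
\]
for large $n$. Under Lemma~\ref{L:expand}(1) there are $O(n/(ud))$ other vertices, and they contribute $O(n/u)$ in all. The lemma now follows from \eqref{E:jensen}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:typical}]
Constants in this proof may depend on $\eta$, but not on the small number $\gamma$ chosen at the end. Take $\Lambda\ge\max(p_0,4/\gamma)$ so large that $\eta_p\le\gamma/4$ for $p\ge\Lambda$ and large $n$. Assume that $G$ is connected and satisfies Lemma~\ref{L:expand} and Proposition~\ref{P:largest}, and let $v$ be a counterexample. List the vertices one level set at a time, in decreasing order of size, and let $\lambda(j)$ be the size of the level set of the $j$th vertex.

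We first find a place in the list where $\lambda(j)$ does not drop too quickly. Put
\[
w_0=\lfloor\eta n/2\rfloor,\qquad w_i=\lfloor(2-2^{-i})w_0\rfloor,\qquad g_i=\log\frac{\lambda(w_0)}{\lambda(w_i)} .
\]
Let $i\ge0$ be least with $g_{i+1}<2^{10(i+1)}$. Then $2^{10i}-1\le g_i\le\log n$, so $2^i\le(1+\log n)^{1/10}$. Write $\lambda=\lambda(w_i)$ and $w=w_{i+1}$. We have $4n/(\gamma p)\le\lambda\le\gamma n/4$.

The level sets divide the first $w$ vertices into classes of sizes $s_1,\dots,s_M$, and only the last class can be a proper part of a level set. Thus $M\le n(\log n)^{-1/5}+1$, and
\begin{equation}\label{E:room}
w-w_i-M\ge2^{-i-2}w_0 .
\end{equation}
We also have
\begin{equation}\label{E:profile}
\sum_{l=1}^M(s_l-1)\log\frac\lambda{s_l}\le-\frac{w_0g_i}2+(w-w_i)g_{i+1}+n\le Cn-\frac{2^{10i}w_0}4 .
\end{equation}
The first term in the middle bounds the contribution of the level sets larger than $\lambda$, for which $s_l-1\ge s_l/2$. The second bounds that of the level sets smaller than $\lambda$. The third allows for the truncation of the last class, since $s_M\log(\lambda(w)/s_M)\le n$. The last inequality uses $w-w_i\le2^{-i}w_0$.

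Now fix $i$, $\lambda$ and $M$, and count the families of $M$ disjoint classes of total size $w$ that satisfy \eqref{E:profile}. There are at most $4^n$ choices for the least elements and the sizes of the classes. Since $\binom n{s-1}\le(en/s)^{s-1}$, the number of families is at most
\begin{equation}\label{E:count}
(n/\lambda)^{w-M}\exp\bigl(Cn-2^{10i}w_0/4\bigr).
\end{equation}

Fix one family. Let $U$ be the lattice of integer valued functions that are constant on each class and zero on the first. It has rank $r=n-w+M-1$, and $L$ is injective on $U$ because $G$ is connected. After subtracting a constant, $v$ is a nonzero element of $U\otimes\F_p$. Consider the $n\times r$ matrix of $L$ on $U$, in the basis of indicator functions. Choose rows that form a basis of its row space modulo $p$, and extend them to a set $R\subseteq V$ of $r$ rows independent over $\Q$. The resulting determinant is nonzero, is divisible by $p$, and has absolute value at most $(2n)^n$. Every element of $U\otimes\F_p$ that is harmonic on $R$ is harmonic everywhere.

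So fix $R$, in at most $2^n$ ways, and condition on the edges meeting $R$. This leaves at most $3n$ choices for $p$. For each, let $v'$ be the first element of $U\otimes\F_p$ that is harmonic on $R$ and has at most $w_i$ vertices in level sets larger than $\lambda$. In the event under consideration, $v'$ exists and is harmonic on $W=V\setminus R$, which has $w-M+1$ elements. Let $A$ consist of the vertices of $W$ whose level set for $v'$ has size at most $\lambda$. By \eqref{E:room}, $|A|\ge2^{-i-2}w_0$. Lemma~\ref{L:order} bounds the probability by $(\gamma\lambda/n)^{w-M}\exp(C2^in)$.

Multiplying by \eqref{E:count} and summing over all choices, we get at most
\[
n^{O(1)}\gamma^{w_0}\max_{i\ge0}\exp\bigl(C2^in-2^{10i}w_0/4\bigr)\le\gamma^{w_0}e^{Cn}.
\]
This tends to $0$ if $\gamma$ is small enough in terms of $\eta$.
\end{proof}

\section{Cyclicity at Large Primes}\label{S:large}

In this section, we prove Theorem~\ref{T:large}.

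\subsection{Subset sums of short sequences}
Erd\H{o}s and R\'enyi \cite{ER} showed that logarithmically many random elements of a finite abelian group have well distributed subset sums. We need a deterministic statement of this kind, in which each term only has to avoid a small set determined by the earlier terms. A \emph{relation} among $t_1,\dots,t_j$ is a vector $\epsilon\in\{0,\pm1\}^j$ with $\sum_l\epsilon_lt_l=0$.

\begin{lemma}\label{L:sums}
Let $n$ be large, let $1/n\le\theta\le1$, and put $\theta'=2/p+\theta(\log n)^{-1/4}$. One can assign to each sequence $t_1,\dots,t_{j-1}$ in $\F_p$ a set $Q(t_1,\dots,t_{j-1})\subseteq\F_p$ of at most $2^{20}/\theta$ elements, with the following properties. Call the index $j$ \emph{bad} for a sequence $(t_l)$ if $t_j\in Q(t_1,\dots,t_{j-1})$.
\begin{enumerate}
\item If at least $1.7\log n$ indices are not bad, then a random subset sum of the sequence has concentration at most $3\theta'$.
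\item Suppose $t_1,\dots,t_{j-1}$ and $t^*_1,\dots,t^*_{j-1}$ have the same relations, and every relation among $t_1,\dots,t_j$ holds among $t_1^*,\dots,t_j^*$. If $j$ is bad for $(t_l)$, then it is bad for $(t_l^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the distribution of a random subset sum of $t_1,\dots,t_{j-1}$. Appending $t$ replaces $f$ by $A_tf$, where $A_tf(x)=(f(x)+f(x-t))/2$. By convexity, $(A_tf-s)_+\le A_t(f-s)_+$ for every $s\ge0$. So no norm of $(f-s)_+$ ever increases, and the sequence passes through the following three stages in order, possibly skipping some.

\emph{Stage 1: $\max f>2\theta$.} Let $h=(f-\theta)_+$, whose support has at most $1/\theta$ elements. Let $S(t)$ be the sum of $(h(x)+h(x'))^{20}$ over $x,x'$ in the support of $h$ with $x-x'=t$, and put $Q=\{t:S(t)>\|h\|_{20}^{20}\}$. Since $\sum_tS(t)\le2^{20}\|h\|_{20}^{20}/\theta$, we have $|Q|\le2^{20}/\theta$. For $t\notin Q$,
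\[
\|A_th\|_{20}\le\tfrac12\bigl(2\|h\|_{20}^{20}+S(t)\bigr)^{1/20}\le\tfrac12\,3^{1/20}\|h\|_{20}\le e^{-.63}\|h\|_{20}.
\]
Throughout this stage $1/n\le\|h\|_{20}\le1$, so it contains at most $(\log n)/.63+1$ indices that are not bad.

\emph{Stage 2: $\max f\le2\theta$ and $\|(f-\theta')_+\|_2^2>\theta'^2/\theta$.} Let $h=(f-\theta')_+$ and $\eps=(\log n)^{-1/2}$. The function $\psi(t)=\sum_xh(x)h(x-t)/\|h\|_2^2$ is positive definite, and $\|\psi\|_1=\|h\|_1^2/\|h\|_2^2\le1/\theta'\le p/2$. Put $Q=\{\psi\ge1-\eps\}$. By Lemma~\ref{L:pd}, $|Q|\le1+6/\theta$. For $t\notin Q$ we have $\|A_th\|_2^2\le(1-\eps/2)\|h\|_2^2$. Throughout this stage $\eps\theta\le\|h\|_2^2\le2\theta$, so it contains $o(\log n)$ indices that are not bad.

\emph{Stage 3: all other $f$.} Let $h=(f-2\theta')_+$. Its support has at most $\|(f-\theta')_+\|_2^2/\theta'^2\le1/\theta$ elements, and we define $Q$ from $h$ as in Stage~1. Initially $\|h\|_{20}\le2\theta n^{1/20}$. After $(\log n)/(20\cdot.63)+o(\log n)$ indices that are not bad, we have $\|h\|_{20}\le\theta'$, and hence $\max f\le3\theta'$.

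Since $1.05/.63<1.7$, this proves (1). In (2), matching subset sums gives a bijection $x\mapsto x^*$ between the supports of $f$ and $f^*$, with $f^*(x^*)=f(x)$, such that $x-x'=t_j$ implies $x^*-x'^*=t^*_j$. So both sequences are in the same stage, and the quantity $S$ or $\psi$ is at least as large for $t_j^*$ as for $t_j$.
\end{proof}

\subsection{Harmonic functions near a pair of vertices}
Given a number $\rho_p<1$, call a pair $\{a,b\}$ \emph{$p$-good} if
\begin{enumerate}
\item some harmonic function $V\to\F_p$ takes different values at $a$ and $b$, and
\item there is a harmonic $v:V\to\F_p$ with $v(a)=v(b)=0$ such that a random subset sum of $(v(y))_{y\in T_{ab}}$ has concentration at most $\rho_p$.
\end{enumerate}
Let $\sigma=\lfloor n/100\rfloor$, and fix disjoint pairs $\{a_i,b_i\}$ for $1\le i\le\sigma$.

\begin{prop}\label{P:good}
There are a constant $p_1$ and a sequence $\eps_n\to0$ such that the following holds with high probability, with $\rho_p=7/p+\eps_n/n$. For every prime $p\ge p_1$ with $r_p\ge2$, at least $\sigma/4$ of the pairs $\{a_i,b_i\}$ are $p$-good.
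\end{prop}

\noindent There are too many functions modulo a large prime for a union bound. We instead follow an irreducible variety that contains the unknown functions, and use the fact that its dimension can drop only $2n$ times. The bookkeeping is modeled on mistake bounds in online learning \cite{Littlestone}.

\begin{proof}
Let $\eta$ be a small absolute constant, chosen below, and let $\Lambda$ be given by Proposition~\ref{P:typical}. We apply Lemma~\ref{L:sums} with
\[
\theta=\frac{2^{20}}\eta\Bigl(\frac\Lambda p+\frac{(\log n)^{1/5}}n\Bigr).
\]
For $p\ge p_1$, with $p_1$ and $n$ large, we have $\theta\le1$ and $3\theta'\le7/p+\eps_n/n$, where $\eps_n=O((\log n)^{-1/20})$. Call $v:V\to\F_p$ \emph{spread} if the preimage of every set of at most $2^{20}/\theta$ values has at most $2\eta n$ elements. By Proposition~\ref{P:typical}, we may assume that all nonconstant harmonic functions are spread. For $\phi:V\to\F_p^2$, put
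\[
v_i^\phi(y)=\det\bigl(\phi(b_i)-\phi(a_i),\ \phi(y)-\phi(a_i)\bigr).
\]
This function vanishes at $a_i$ and $b_i$.

For each $p\ge p_1$ with $r_p\ge2$, choose $\phi$ whose two coordinates are harmonic and independent modulo constants. If $\phi(a_i)\ne\phi(b_i)$, then $v_i^\phi$ is harmonic and nonconstant, hence spread. With high probability, $\phi$ can be chosen for each $p$ so that $\phi(a_i)=\phi(b_i)$ for fewer than $\sigma/4$ indices. Indeed, by symmetry we may choose the pairs at random after $G$ and $\phi$. By Proposition~\ref{P:largest}, the probability of failure for one prime is then at most $2^\sigma(2\eta_p)^{\sigma/4}\le2^{-\sigma}$, and there are at most $3n$ primes to consider.

Let $V'$ be the set of vertices outside the pairs. The sets $T_{a_ib_i}\cap V'$ are independent. We generate each as an initial segment of a uniformly random ordering $y_{i,1},y_{i,2},\dots$ of $V'$, with an independent binomial length of mean $2q(1-q)|V'|\ge1.96\log n$. With high probability, fewer than $\sigma/4$ of these lengths are less than $J=\lceil1.9\log n\rceil$. For $j\le J$, let
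\[
t_{i,j}(\phi)=v_i^\phi(y_{i,j}),
\]
a polynomial of degree at most $2$ in the $2n$ coordinates of $\phi$. Call the step $(i,j)$ \emph{bad for $\phi$} if $j$ is bad for the sequence $t_{i,1}(\phi),\dots,t_{i,J}(\phi)$.

Fix a prime $p_1\le p\le n^n$ and a set $I$ of indices. Let $\Phi$ be the set of all $\phi:V\to\F_p^2$ such that $v_i^\phi$ is spread for every $i\in I$. This set does not depend on $G$. Put $m=\sigma(\log n)/20$. We claim that, for an absolute constant $C$,
\begin{equation}\label{E:uniform}
\PP(\text{some $\phi\in\Phi$ has at least $m$ bad steps with $i\in I$})\le e^{Cn\log n}(3\eta)^{m-2n}.
\end{equation}
Granting this, choose $\eta$ so small that the sum of \eqref{E:uniform} over all $p$ and $I$ tends to $0$. Then, for each of the harmonic $\phi$ chosen above, fewer than $\sigma/4$ indices $i$ with $\phi(a_i)\ne\phi(b_i)$ have $.2\log n$ or more bad steps. We have now excluded fewer than $3\sigma/4$ pairs. The others are $p$-good by Lemma~\ref{L:sums}(1), since extra terms do not increase the concentration of a subset sum.

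It remains to prove \eqref{E:uniform}. We work over $\overline\F_p$ and use B\'ezout's inequality \cite{Heintz} in the following form. If $X$ is an irreducible affine variety and $g$ is a polynomial of degree at most $2$ that does not vanish identically on $X$, then the components of $X\cap\{g=0\}$ have dimension $\dim X-1$ and total degree at most $2\deg X$. Replacing $X$ by such a component will be called a \emph{cut} by $g$.

Order the steps $(i,j)$ with $i\in I$ lexicographically. A \emph{plan} assigns to each step $(i,j)$ a list of vectors in $\{0,\pm1\}^j$, with at most $2n$ vectors in all, and marks at least $m-2n$ steps whose lists are empty. The number of plans is at most $(\sigma J3^J+1)^{2n}2^{\sigma J}\le e^{Cn\log n}$. To run a plan, start with $X=\mathbb A^{2n}$ and do the following at each step $(i,j)$.
\begin{itemize}
\item If the step is marked, let $\phi^*$ be the first point of $\Phi\cap X$ at which $t_{i,1},\dots,t_{i,j-1}$ satisfy only the relations that hold identically on $X$. Then reveal $y_{i,j}$, and require that the step be bad for $\phi^*$.
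\item Otherwise, reveal $y_{i,j}$. For each listed vector $\epsilon$ in turn, cut $X$ by $\sum_l\epsilon_lt_{i,l}$, choosing a component at random with probability proportional to its degree.
\end{itemize}
The run succeeds if all these operations are possible and all requirements are met. At a marked step, $\phi^*$ is chosen before $y_{i,j}$ is revealed, $v_i^{\phi^*}$ is spread, and $y_{i,j}$ is uniform on at least $.97n$ vertices. So each plan succeeds with probability at most $(3\eta)^{m-2n}$.

Conversely, fix the $y_{i,j}$ and suppose $\phi\in\Phi$ has at least $m$ bad steps. Construct a chain of varieties through $\phi$ as follows. At step $(i,j)$, as long as some relation among $t_{i,1},\dots,t_{i,j}$ holds at $\phi$ but not identically on $X$, cut by it and keep a component containing $\phi$. There are at most $2n$ cuts. Record them in a plan, and mark the bad steps at which no cut occurs.

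A run of this plan passes from one variety $X$ of the chain to the next one $X'$ with probability at least $\deg X'/(2\deg X)$. The product of these ratios is at least $2^{-2n}$. Along this chain the run cannot fail. At a marked step, $\phi$ itself is a candidate for $\phi^*$, so $\phi^*$ exists and has the same relations as $\phi$ among the first $j-1$ terms. Since no cut occurs, every relation at $\phi$ among the first $j$ terms holds on $X$, and hence at $\phi^*$. By Lemma~\ref{L:sums}(2), the step is bad for $\phi^*$. The probability in \eqref{E:uniform} is therefore at most $2^{2n}$ times the sum of the success probabilities of all plans. This proves the claim.
\end{proof}

\subsection{Summing over primes}
Write $\tau_{ab}=\det L[V\setminus\{a,b\}]$. Let $K_{ab}$ be the space of functions $V\to\F_p$ that vanish at $a$ and $b$ and are harmonic elsewhere, so $K_{ab}\ne0$ exactly when $p\mid\tau_{ab}$. For $v\in K_{ab}$, we have $Lv=s(\one_a-\one_b)$ for some $s\in\F_p$. If $w$ is harmonic, then $0=w^tLv=s(w(a)-w(b))$. Thus
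\begin{equation}\label{E:separate}
\text{if a harmonic function separates $a$ and $b$, then all of $K_{ab}$ is harmonic.}
\end{equation}

\begin{lemma}\label{L:green}
With high probability, for every odd prime $p_0\le p\le n^2$ with $r_p\le1$, the proportion of pairs $\{a,b\}$ with $p\mid\tau_{ab}$ is at most $3\sqrt{\eta_p}$.
\end{lemma}

\begin{proof}
Suppose $r_p=1$, and let $w$ be a nonconstant harmonic function. If $w(a)\ne w(b)$, then $K_{ab}=0$ by \eqref{E:separate}. So the bound follows from Proposition~\ref{P:largest}.

Suppose $r_p=0$. Let $g$ be the inverse of $L[V\setminus\{n\}]$ modulo $p$, extended by zero to a symmetric matrix on $V$. Then $u_{ab}=g(a,\cdot)-g(b,\cdot)$ satisfies $Lu_{ab}=\one_a-\one_b$, and this equation determines it up to a constant. So $p\mid\tau_{ab}$ implies $u_{ab}(a)=u_{ab}(b)$, that is, $2g(a,b)=g(a,a)+g(b,b)$. If $p$ divides both $\tau_{ab}$ and $\tau_{a'b}$, it follows that
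\[
2u_{aa'}(b)=g(a,a)-g(a',a').
\]
For distinct $a,a'\notin Z$, Proposition~\ref{P:largest} shows that at most $\eta_pn$ vertices $b$ satisfy this. If $N_b$ is the number of $a\ne b$ with $p\mid\tau_{ab}$, we get $\sum_bN_b^2\le\eta_pn^3+(2|Z|+1)n^2\le2\eta_pn^3$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:large}]
Let $z\ge\max(p_0,p_1)$, and let $\{a,b\}$ be a uniformly random pair, independent of $G$. Condition on the pair, on the edges that avoid it, and on $\xi_{ay}+\xi_{by}$ for all $y\notin\{a,b\}$. This determines $\tau_{ab}$, $T_{ab}$, and the spaces $K_{ab}$.

If $\{a,b\}$ is $p$-good, then $K_{ab}$ contains a function whose random subset sum over $T_{ab}$ has concentration at most $\rho_p$. In particular $p\mid\tau_{ab}$. Let $v$ be the first such function. By \eqref{E:separate}, $v$ must be harmonic at $a$, which means that $\sum_y\xi_{ay}v(y)=0$. Given the conditioning, this sum is a constant plus a random subset sum over $T_{ab}$. So the conditional probability that $\{a,b\}$ is $p$-good is at most $\rho_p\one_{p\mid\tau_{ab}}$.

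Let $\cG$ be the event that $G$ is connected and satisfies Proposition~\ref{P:good} and Lemma~\ref{L:green}. By Markov's inequality and the symmetry between pairs, for $p>z$ we have
\[
\PP(\cG,\ r_p\ge2)\le4\,\PP(\{a,b\}\text{ is $p$-good})\le4\rho_p .
\]
In the same way,
\begin{align*}
\PP(\cG,\ r_p\ge2\text{ for some }p>z)&\le4\,\PP(\{a,b\}\text{ is $p$-good for some }p>z)\\
&\le4\,\E\min\Bigl(1,\sum_{p>z,\ p\mid\tau_{ab}}\rho_p\Bigr).
\end{align*}
On $\cG$, the integer $\tau_{ab}$ has at most $3n$ prime factors. So the terms $\eps_n/n$, and the terms $7/p$ with $p>n^2$, contribute $o(1)$. The complement of $\cG$ also contributes $o(1)$. By Lemma~\ref{L:green}, what remains is at most
\[
28\sum_{z<p\le n^2}\frac{3\sqrt{\eta_p}+4\rho_p}p\le C\sum_{p>z}p^{-1-1/40}+Cd^{-1/40}\log\log n .
\]
Since $d\ge\log n$, the theorem follows.
\end{proof}

\section{Computing Moments}\label{S:moments}

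In this section, we prove Theorem~\ref{T:local}. We use the Fourier method of Wood \cite{Wood} and the moments with pairings introduced by Hodges \cite{Hodges}, with estimates that remain valid up to the threshold.

Let $\widehat J$ be the group of harmonic functions $V\to\Q/\Z$, modulo constants. Lifting functions to $\Q^V$, we give it the pairing $f^tLg$ modulo $\Z$. If $G$ is connected, then $f\mapsto Lf$ identifies $\widehat J$ with $\Jac(G)$, respecting the pairings. Fix a finite abelian group $A$ of order $m$ and a symmetric bilinear map $\beta:A\times A\to\Q/\Z$, possibly degenerate. Let $N(A,\beta)$ be the number of injective homomorphisms $A\to\widehat J$ that pull the pairing back to $\beta$. Constants in this section may depend on $A$. Recall the event $\cE$ of Lemma~\ref{L:sparse}.

\begin{thm}\label{T:moments}
We have $\E[\one_\cE N(A,\beta)]\to1/\#A$.
\end{thm}

\subsection{The contribution of one function}
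Let $A^*=\Hom(A,\Q/\Z)$. A homomorphism $A\to(\Q/\Z)^V$ is the same as a function $F:V\to A^*$. Fix generators $g_1,\dots,g_k$ of $A$, and let $f_i(x)\in[0,1)$ be the lift of $F(x)(g_i)$. Allowing the $\xi_{xy}$ to be arbitrary integers, we get a homomorphism
\[
\Theta_F(\xi)=\bigl(LF,\ (f_i^tLf_j)_{i,j}\bigr)\in(A^*)^V\times(\Q/\Z)^{k\times k}.
\]
Put $t_\beta=(0,(\beta(g_i,g_j))_{i,j})$. Then $mN(A,\beta)$ is the number of $F$ with $\Theta_F(\xi)=t_\beta$ such that $x\mapsto F(x)(g)$ is nonconstant for every $g\ne0$. Define
\[
\Delta(F)=\sum_{\chi\in A^*}\Bigl|\frac{|F^{-1}(\chi)|}n-\frac1m\Bigr| .
\]

\begin{lemma}\label{L:fourier}
Suppose $\Delta(F)\le1/(10m)$. Then the image of $\Theta_F$ has order $m^n$ and contains $t_\beta$. With $d'=nq(1-q)$, the following hold uniformly for $t$ in this image.
\begin{enumerate}
\item If $d'\ge.9\log n$ and $n$ is large, then $\PP(\Theta_F(\xi)=t)\le e^{\sqrt n}m^{-n}$.
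\item If $d'-\log n\to\infty$ and $\Delta(F)\le1/\log n$, then $\PP(\Theta_F(\xi)=t)=(1+o(1))m^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\xi$ ranges over integer vectors, $L$ ranges over all integral symmetric bilinear forms on the lattice $X=\Z^V/\Z\one$, of rank $n-1$. Let $X'=X+\sum_i\Z f_i$. Since $F$ is surjective, $X'/X\cong A$. The kernel of $\Theta_F$ consists of the forms that are integral on $X'$. If $a_1,\dots,a_{n-1}$ are the elementary divisors of $X$ in $X'$, this kernel has index $\prod_{i\le j}a_ia_j=m^n$. As $X'$ is free, the pullback of $\beta$ to $X'$ lifts to a rational symmetric form, and this form maps to $t_\beta$.

Identify a character of the image with its values $c_{xy}\in\Q/\Z$ on single edges. These have denominators dividing $m^2$, and
\[
c_{xy}=(F(x)-F(y))(Y(x)-Y(y))+\sum_{i,j}z_{ij}(f_i(x)-f_i(y))(f_j(x)-f_j(y))
\]
for some $Y:V\to A$ and integers $z_{ij}$. Fourier inversion gives
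\begin{equation}\label{E:fourier}
\bigl|m^n\PP(\Theta_F(\xi)=t)-1\bigr|\le\sum_{c\ne0}\exp\Bigl(-q(1-q)\sum_{x<y}(1-\cos2\pi c_{xy})\Bigr).
\end{equation}

Given $Y$ and $z$, let $Y_0(x)$ be a most common value of $Y$ on the fiber of $F$ containing $x$, chosen once for each fiber. The set $V_0$ where $Y=Y_0$ contains at least $n/(2m^2)$ vertices of each fiber. The character $c^0$ given by $(Y_0,z)$ depends only on the fibers of $x$ and $y$, vanishes within each fiber, and agrees with $c$ on $V_0$. If $c^0\ne0$, then $c$ has at least $n^2/(4m^4)$ nonzero entries. If $c^0=0$, then $c$ is given by $(Y',0)$, where $Y'=Y-Y_0$. For each $x$ with $Y'(x)\ne0$, we then have $c_{xy}\ne0$ for all $y\in V_0$ in some fiber. So either $c$ has at least $n^2/(20m^4)$ nonzero entries, or it is given by $(Y',0)$ with $Y'$ supported on $b\le n/10$ vertices.

Characters of the first kind contribute at most $m^ne^{-\kappa d'n}=o(1)$ to \eqref{E:fourier}, for some constant $\kappa>0$. For the second kind, fix $x$ in the support of $Y'$. The average of $\cos2\pi(F(x)-F(y))(Y'(x))$ over $y\in V$ is at most $\Delta(F)$. So the sum of $1-\cos2\pi c_{xy}$ over $y$ outside the support is at least $n-n\Delta(F)-2b$. These characters therefore contribute at most
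\[
\sum_{1\le b\le n/10}\binom nbm^b\exp\bigl(-d'b(1-\Delta(F)-2b/n)\bigr).
\]
This is at most $\exp(mne^{-.7d'})$, which gives (1). In (2), the $b$th term is at most $(mne^{-d'(1-3/\log n)})^b$ if $b\le n/\log n$, and at most $(em\,n^{-.7}\log n)^b$ otherwise. Both bases tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:moments}]
We divide the $m^n$ functions $F$ into three classes, whose sizes we estimate by Hoeffding's inequality.

First, consider $F$ with $\Delta(F)\le1/(2\log n)$. These form a proportion $1-o(1)$ of all functions, and each has $\PP(\Theta_F(\xi)=t_\beta)=(1+o(1))m^{-n}$. We check that intersecting with $\cE$ does not change this. Let $B$ be small, and condition on the edges meeting $B$, which determine $U_0(B)$ and $U_1(B)$. The equation $\Theta_F(\xi)=t_\beta$ then prescribes the value of the corresponding homomorphism for the graph induced on $V\setminus B$. Apply Lemma~\ref{L:fourier} to that graph, using (2) if $|B|\le n/\log^2n$ and (1) otherwise. In both cases the conditional probability is at most $C^{|B|}m^{-n}$. By Lemma~\ref{L:sparse}(1), the probability that $\Theta_F(\xi)=t_\beta$ and $\cE$ fails is $o(m^{-n})$. So this class contributes $1+o(1)$ to $m\,\E[\one_\cE N(A,\beta)]$.

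Second, the $F$ with $1/(2\log n)<\Delta(F)\le1/(10m)$ form a proportion at most $e^{-cn/\log^2n}$. They contribute $o(1)$, by Lemma~\ref{L:fourier}(1).

The remaining $F$ form a proportion at most $e^{-cn}$. If such an $F$ is ever counted on $\cE$, then for each $g\ne0$ the function $x\mapsto F(x)(g)$ differs from every constant at more than $b_0$ vertices. So we can greedily choose $\lceil b_0/2\rceil$ disjoint pairs of vertices that it separates. Let $W$ be the union of these pairs over all $g$, so that $|W|=o(n)$. Condition on all edges except those between $W$ and its complement. The values $(LF)(x)$ for $x\notin W$ are now independent, and for $g\ne0$ the expression $(LF)(x)(g)$ involves at least $b_0/2$ of the remaining variables with nonzero coefficient. Hence all nontrivial Fourier coefficients of $(LF)(x)$ have absolute value at most $e^{-c\alpha b_0}=o(1)$. It follows that $\PP(LF=0)\le m^{-n}e^{o(n)}$, and this class also contributes $o(1)$.
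\end{proof}

\subsection{From moments to probabilities}
General inversion theorems for moments are due to Sawin and Wood \cite{SW}. Here a direct inclusion-exclusion is enough.

\begin{proof}[Proof of Theorem~\ref{T:local}]
If $\iota:\Gamma\to\widehat J$ respects the pairings, then $\widehat J=\iota(\Gamma)\oplus\iota(\Gamma)^\perp$, because $\delta$ is perfect. Let $s_p(\iota)$ be the dimension of the $p$-torsion of $\iota(\Gamma)^\perp$. Then
\begin{equation}\label{E:detect}
\#\Aut(\Gamma,\delta)\cdot\one_{\widehat J_P\cong(\Gamma,\delta)}=\sum_\iota\prod_{p\in P}\one_{s_p(\iota)=0}.
\end{equation}
Let $u_{p,k}(s)=p^{k(k-1)/2}\binom sk_p$, where $\binom sk_p$ counts the $k$-dimensional subspaces of $\F_p^s$. For $s,K\ge1$, induction on $K$ gives
\[
\sum_{k<K}(-1)^ku_{p,k}(s)=(-1)^{K-1}p^{K(K-1)/2}\binom{s-1}{K-1}_p .
\]
So for all $s\ge0$, this alternating sum differs from $\one_{s=0}$ by at most $u_{p,K}(s)$. For $\mathbf k=(k_p)_{p\in P}$, put $M_{\mathbf k}=\sum_\iota\prod_pu_{p,k_p}(s_p(\iota))$. Then \eqref{E:detect} differs from $\sum_{\max k_p<K}(-1)^{\sum k_p}M_{\mathbf k}$ by at most $\sum_{\max k_p=K}M_{\mathbf k}$.

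Let $E=\bigoplus_p(\Z/p\Z)^{k_p}$. The number of pairs consisting of $\iota$ and a subgroup of $\iota(\Gamma)^\perp$ isomorphic to $E$ is $\sum_\beta N(\Gamma\oplus E,\delta\oplus\beta)/\#\Aut(E)$, where $\beta$ runs over the $\prod_pp^{k_p(k_p+1)/2}$ symmetric forms on $E$. By Theorem~\ref{T:moments},
\[
\E[\one_\cE M_{\mathbf k}]\to\frac1{\#\Gamma}\prod_{p\in P}\frac{p^{k_p(k_p-1)}}{\#\GL_{k_p}(\F_p)}=\frac1{\#\Gamma}\prod_{p\in P}\frac{p^{-k_p}}{\prod_{i=1}^{k_p}(1-p^{-i})}.
\]
These limits are summable over $\mathbf k$, and Euler's identities give
\[
\sum_{k\ge0}\frac{(-1)^kp^{-k}}{\prod_{i=1}^k(1-p^{-i})}=\prod_{i\ge1}(1+p^{-i})^{-1}=\prod_{i\ge1}(1-p^{1-2i}).
\]
Take expectations in \eqref{E:detect} on the event $\cE$, let $n\to\infty$, and then let $K\to\infty$. Since with high probability $\cE$ holds and $G$ is connected, the theorem follows.
\end{proof}

\section{The Exact Range of Edge Probabilities}\label{S:threshold}

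We use two averages computed in \cite[Proposition~9 and Theorem~10]{CKLPW}. Under $\mu_p$, the probability that the group is cyclic is $\prod_{i\ge1}(1-p^{-1-2i})$, and the expected number of surjections onto $(\Z/p\Z)^k$ is $p^{k(k-1)/2}$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Assume (a), and let $P'\supseteq P$ be the set of all primes up to $z$. Since $\mu_{P'}$ is a probability measure, Theorem~\ref{T:local} implies that the law of $\Jac(G)_{P'}$ converges to it in total variation. So the probability that $\Jac(G)_P\cong(\Gamma,\delta)$ and $r_p\le1$ for all $p\in P'\setminus P$ tends to
\[
\mu_P(\Gamma,\delta)\prod_{p\in P'\setminus P}\ \prod_{i\ge1}(1-p^{-1-2i}).
\]
Letting $z\to\infty$ and applying Theorem~\ref{T:large} gives (b).

Conversely, assume (b), and let $k\ge2$. By Markov's inequality, the $\mu_p$-measure of the groups of rank at least $k$ is at most $p^{k(k-1)/2}/\#\GL_k(\F_p)\le4p^{-k(k+1)/2}$. Sum (b) over all $(\Gamma,\delta)$ of rank less than $k$, and let $P$ increase to the set of all primes. We obtain
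\begin{equation}\label{E:tail}
\liminf_{n\to\infty}\PP(G\text{ is connected and }r_p<k\text{ for all }p)\ge1-C2^{-k(k+1)/2}.
\end{equation}
In particular $G$ is connected with high probability, so $nq-\log n\to\infty$ \cite[Theorem~7.3]{Bollobas}.

Suppose that $n(1-q)\le\log n+s$ along a subsequence, for some constant $s$. Let $D$ be the set of vertices adjacent in $G$ to all others. These are the isolated vertices of the complement. The number of isolated vertices of $G(n,(\log n+s)/n)$ tends to a Poisson variable of mean $e^{-s}$ \cite[Section~7.1]{Bollobas}. By monotonicity, $\liminf\PP(|D|\ge k+2)\ge e^{-Ck\log k}$ along the subsequence, with $C$ depending only on $s$.

Every function $v$ supported on $D$ with sum zero satisfies $Lv=nv$. So if $|D|\ge k+2$ and $p$ is any prime factor of $n$, the harmonic functions modulo $p$ have dimension at least $k+1$, and $r_p\ge k$. For large $k$ this contradicts \eqref{E:tail}. Hence $n(1-q)-\log n\to\infty$, and (a) holds.
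\end{proof}

\end{document}
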